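\documentclass[a4paper,11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\JF}{F_{\xx}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\rank}{\mathrm{rank}}

\newtheorem{example}{EXAMPLE}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{define}[theorem]{Definition}

\newenvironment{proof}{{\bf{Proof. }}}{\hfill $\square$\\}

\title{Isolated Singular Solutions of Polynomial Systems\\ in Deterministic Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\noindent We show that an isolated singular solution of a polynomial system can be refined to $N$ bits by a deterministic algorithm whose bit cost is polynomial in $N$, in the size of the input and in the \L ojasiewicz exponent of the solution. This exponent is at most the depth plus one. The bound does not involve the multiplicity, the winding number or any condition number of a deflated system, and the starting point only has to satisfy one explicit inequality. In the same time we obtain a slightly perturbed system which provably has an isolated singular solution at the computed point. The method follows a homotopy curve along a complex path chosen by an effective maximum principle.

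\section{Introduction}\label{intro}

Near a singular solution, Newton's method may slow down \cite{Rall} or be repelled \cite{GO}. The usual remedy is deflation \cite{OWM,LVZ}, which adds derivatives to the system until the solution becomes regular. Each step may double the size of the system, and the number of steps is bounded by the depth of the solution \cite{DZ}. Lecerf \cite{Lecerf} gave a quadratic iteration whose overhead grows with the square of the multiplicity $\mu$. The methods of \cite{HMS,MMS} that work with a basis of the local dual space handle at least $\mu$ quantities. All these bounds can be exponential in the number $n$ of variables, since a solution of corank $\kappa$ has $\mu\geq 2^\kappa$. Quantitative convergence theorems, such as those of \cite{GY}, are expressed through invariants of the deflated system.

In \cite{RG}, Rump and Graillat used a smoothing parameter to verify a double root of a slightly perturbed system. In \cite{LZ}, Li and Zhi extended this to arbitrary isolated singular solutions. Their augmented system is square and regular, and has $2^kn$ equations after $k$ deflations.

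Homotopy endgames \cite{MSW1,MSW2} avoid deflation. They fit a Puiseux series to a solution path, or follow the path around a loop until it closes. The relevant invariant is then the winding number, which equals the least common multiple of $p_1,\ldots,p_n$ for the system $\{x_1^{p_1},\ldots,x_n^{p_n}\}$. Recent work includes spiral contours \cite{CHW} and a superlinear endgame for corank one \cite{KKZ}. The convergence statements concern a fixed system and a sufficiently small neighborhood of the solution.

Away from the endpoint, the number of continuation steps is bounded by the length of the path in the condition metric \cite{Shub}. Beltr\'an and Shub \cite{BS} proved that short paths exist in this metric, but their construction uses the root that is sought. Polynomial bounds for actual algorithms have been obtained on average over the input \cite{BP,Lairez}. Such averages say nothing about singular systems, which have measure zero.

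To our knowledge, it has therefore been open whether a general isolated singular solution can be computed in polynomial time, even from a good approximation.

\paragraph{\bf{Main contribution}}
Let $F$ be a square polynomial system, given by a straight-line program of polynomially bounded degree, and let $\tilde{\xx}$ be a starting point. Our only hypothesis is that the component of $\tilde{\xx}$ in the set $\{\|F\|\leq2\|F(\tilde{\xx})\|\}$ lies in a given box. We prove that the residual can then be reduced by the factor $2^{-N}$, within that component, in deterministic time polynomial in $N$ and in the size of the input, see Theorem \ref{residual}.

For an isolated solution $\hat{\xx}$ with \L ojasiewicz exponent $\theta$, this gives $N$ correct bits in time polynomial in $\theta$, $N$ and the input size, see Theorem \ref{forward}. No rank decision is made. The problem treated in \cite{LZ} is then solved in polynomial time, and the isolatedness of the perturbed solution is certified as well, see Theorem \ref{verify}. A method which computes the multiplicity cannot meet these bounds unless $\#\mathrm{P}$-hard problems can be solved in polynomial time, see Example \ref{subset}.

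The proof uses the freedom to choose a complex path. We construct a potential which is bounded in terms of the input. Whatever limits the length of a Taylor step also allows that step to increase the potential by a fixed factor. The ingredients are classical: the Newton homotopy \cite{Smale}, Taylor steps of high order as in \cite{PG}, and the progress obtained from a large Taylor coefficient in constructive proofs of the fundamental theorem of algebra \cite{Kneser}. The new part is the potential of Section \ref{potential}.

The result is a complexity theorem. The convergence is not quadratic, the exponents and constants are large, and the algorithm has not been implemented. We do not settle whether quadratic convergence is possible at a cost per step polynomial in $n$ and the depth.

\paragraph{\bf{Structure of the paper}}
Section \ref{pre} fixes the notation and the input model. In Section \ref{walk}, we show how to walk out of a box along a level curve of a polynomial map in polynomial time. Section \ref{alg} applies this to the computation and verification of singular solutions. Two examples are worked out in Section \ref{exa}.

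\section{Preliminaries}\label{pre}

We write $\|\cdot\|$ for the maximum norm, and \emph{rational} means belonging to $\mathbb{Q}(\sqrt{-1})$. Let $F=\{f_1,\ldots,f_n\}$ be a system in $\CC[\xx]=\CC[x_1,\ldots,x_n]$ with Jacobian matrix $\JF$.

\begin{define}
Let $\hat{\xx}$ be an isolated solution of $F(\xx)=\mathbf{0}$. Its corank is $n-\rank(\JF(\hat{\xx}))$, and it is singular if the corank is positive. Let $I$ be the ideal generated by $F$ in the local ring at $\hat{\xx}$, and let $\mathfrak{m}$ be the maximal ideal. The multiplicity $\mu$ is the codimension of $I$. The index $\rho$ is the least integer with $\mathfrak{m}^\rho\subseteq I$, and $\rho-1$ is the depth.
\end{define}

\begin{define}\label{loj}
We call $(R,\omega,\theta)$ isolation data for $\hat{\xx}$ if $0<R\leq1/2$, $\omega>0$, $\theta$ is a positive integer, and
\begin{equation}\label{lojineq}
\|F(\xx)\|\geq\omega\|\xx-\hat{\xx}\|^{\theta}\quad\mbox{when}\quad\|\xx-\hat{\xx}\|\leq R.
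\end{equation}
\end{define}

Since $(x_i-\hat{x}_i)^\rho\in I$ for all $i$, every isolated solution has isolation data with $\theta=\rho$. The least possible integer $\theta$ is the \L ojasiewicz exponent, rounded up.

\begin{define}
A system has size at most $s$ if it is given by a division-free straight-line program with at most $s$ inputs and $s$ gates, whose constants are rational of bit length at most $s$, and whose formal degree is at most $s$. Here inputs and constants have formal degree $1$, a sum has the larger formal degree of its operands, and a product has the sum of the two.
\end{define}

Dense and sparse systems have size polynomial in their degree and in the length of their description. By induction over the gates, each polynomial computed by a program of size $s$ has degree at most $s$. Moreover, the sum of the moduli of its coefficients and a common denominator of them are at most $2^{s^{O(1)}}$. Hence the system and its Jacobian matrix can be evaluated exactly in polynomial time, at rational points and at univariate rational polynomials. Every bound written $s^{O(1)}$ below is a fixed polynomial, which the algorithm can compute.

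We use two standard facts about a polynomial $q(\sigma)$ of degree at most $\Delta$. Put $|q|_r=\max_{|\sigma|\leq r}|q(\sigma)|$. Parseval's identity and Bernstein's inequality give, respectively,
\begin{align}
|q|_r^2&\geq|q(0)|^2+r^2|q'(0)|^2,\label{parseval}\\
|q'|_r&\leq(\Delta/r)\,|q|_r.\label{bernstein}
\end{align}

\section{A Polynomial Walk Along a Homotopy Curve}\label{walk}

Let $H$ be a system of $n$ polynomials in the $n+1$ variables $\zz=(\xx,\tau)$, and put $J=\det H_{\xx}$. Let $A$ and $K$ be positive integers, and set
\[
w=J\tau^A,\qquad Z=\{\|\xx\|\leq1,\ |\tau|\leq2^K\},\qquad Z^+=\{\|\xx\|\leq2,\ |\tau|\leq2^{K+1}\}.
\]
We are given a rational point $\zz_0\in Z$ with $w(\zz_0)\neq0$. In this section, $s$ is an upper bound for $A$, $K$, the size of $H$ and the bit length of $\zz_0$. Our aim is to leave $Z$ while keeping $H$ almost constant and $|w|$ large.

Call a point $\zz\in Z$ \emph{admissible} if $|w(\zz)|\geq|w(\zz_0)|/2$. The nonzero rational number $w(\zz_0)$ has modulus at least $2^{-s^{O(1)}}$, and $|J|$ and $|\tau|$ are at most $2^{s^{O(1)}}$ on $Z^+$. We can therefore fix an integer $M=s^{O(1)}$, $M\geq K$, such that
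\begin{equation}\label{Mbounds}
\begin{array}{ll}
\|H\|\leq2^M,\quad|w|\leq2^M&\mbox{on }Z^+,\\[2pt]
|J|\geq2^{-M},\quad|\tau|\geq2^{-M},\quad |w|\geq 2^{-M}&\mbox{at admissible points.}
\end{array}
\end{equation}
The construction also depends on a Taylor order $d\geq1$, which will be chosen in (\ref{order}).

\subsection{The Taylor step}

Where $J\neq0$, consider the vector field
\[
D=\frac{\partial}{\partial\tau}-(H_{\xx}^{-1}H_\tau)\cdot\frac{\partial}{\partial\xx}.
\]
It satisfies $DH=\mathbf{0}$ and $D\tau=1$. Define
\[
\vv_k=\frac{1}{k!}D^k\xx,\qquad\VV_k=J^{2k}\vv_k,\qquad k\geq0.
\]
Thus $\vv_0=\xx$ and $D\vv_k=(k+1)\vv_{k+1}$. The vectors $\vv_k(\zz)$ are the Taylor coefficients, with respect to $\tau$, of the level curve of $H$ through $\zz$.

\begin{lemma}\label{coeff}
The entries of $\VV_k$ are polynomials in $\zz$. Their degrees, the logarithms of the sums of the moduli of their coefficients, and the bit lengths of their common denominators are at most $(s+k)^{O(1)}$. At a rational point with $J\neq0$, the vectors $\vv_1,\ldots,\vv_d$ can be computed exactly in time polynomial in $s$, $d$ and the bit length of the point.
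\end{lemma}
\begin{proof}
By Cramer's rule, $E=JD$ is a polynomial vector field. We have $\VV_0=\xx$ and
\[
(k+1)\VV_{k+1}=J\cdot E\VV_k-2k\,(EJ)\,\VV_k .
\]
Each application of this recurrence adds $s^{O(1)}$ to the degree. It multiplies the sum of the moduli of the coefficients by at most $2^{s^{O(1)}}(1+\deg\VV_k)$, and the denominator by at most $(k+1)2^{s^{O(1)}}$. This proves the first two assertions, and shows that the values $\vv_k(\zz)$ have polynomial bit length.

These values are obtained successively by solving linear systems. Indeed, for $k\geq1$ the vector $-H_{\xx}(\zz)\vv_k(\zz)$ is the coefficient of $\sigma^k$ in $H(\sum_{j<k}\vv_j(\zz)\sigma^j,\tau+\sigma)$.
\end{proof}

Let $\zz$ be admissible. Let $h$ be the largest integer power of $2$, with exponent of either sign, such that
\begin{equation}\label{radius}
h\leq|\tau|\qquad\mbox{and}\qquad\|\vv_k(\zz)\|\,h^k\leq1\quad(1\leq k\leq d).
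\end{equation}
We put $r=h/8$ and
\begin{equation}\label{predictor}
\zz(\sigma)=(\xx(\sigma),\tau+\sigma),\qquad\xx(\sigma)=\sum_{k=0}^d\vv_k(\zz)\sigma^k.
\end{equation}
For every polynomial $g$, the derivative of $g(\zz(\sigma))$ at $\sigma=0$ is $Dg(\zz)$.

\begin{lemma}\label{drift}
For $|\sigma|\leq r$ we have $\|\xx(\sigma)-\xx\|\leq1/7$, $|\sigma|\leq|\tau|/8$ and
\[
\|H(\zz(\sigma))-H(\zz)\|\leq2^{M-2d-1}.
\]
\end{lemma}
\begin{proof}
The first two bounds follow from (\ref{radius}). For $|\sigma|\leq h/2$, the same inequalities give $\zz(\sigma)\in Z^+$, so $H(\zz(\sigma))-H(\zz)$ has norm at most $2^{M+1}$. This difference vanishes to order $d+1$ at $\sigma=0$. By the Schwarz lemma, its norm is at most $2^{M+1}4^{-(d+1)}$ for $|\sigma|\leq h/8$.
\end{proof}

The radius $r$ may be exponentially small, so the distance travelled is not a useful measure of progress. The next lemma provides another one. Let $\GG$ be the list of $nd+2$ polynomials consisting of $\tau$, $J$ and the entries of $\VV_0,\ldots,\VV_{d-1}$.

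\begin{lemma}\label{fast}
At every admissible point $\zz$ there are $g\in\GG$ and a real number $G\geq2^{-3Md}$ such that
\[
|g(\zz)|\leq G\qquad\mbox{and}\qquad r\,|Dg(\zz)|\geq G/64.
\]
\end{lemma}
\begin{proof}
All functions are evaluated at $\zz$. If $2h>|\tau|$, take $g=\tau$ and $G=|\tau|$. If $|DJ|\geq|J|/(8h)$, take $g=J$ and $G=|J|$. In both cases $G\geq2^{-M}$ by (\ref{Mbounds}).

Suppose now that $2h\leq|\tau|$ and $|DJ|<|J|/(8h)$. By the maximality of $h$, there is a least $k\in\{0,\ldots,d-1\}$ with $\|\vv_{k+1}\|>(2h)^{-(k+1)}$. Then $\|\vv_k\|\leq(2h)^{-k}$. For $k=0$ this holds because $\|\xx\|\leq1$. Choose $i$ with $|v_{k+1,i}|=\|\vv_{k+1}\|$, and take
\[
g=J^{2k}v_{k,i},\qquad G=|J|^{2k}(2h)^{-k}.
\]
Clearly $|g|\leq G$. Also $G\geq2^{-3Mk}$, because $|J|\geq2^{-M}$ and $2h\leq2^K\leq2^M$. Finally,
\[
|Dg|=|J|^{2k}\left|(k+1)v_{k+1,i}+2k\,v_{k,i}\frac{DJ}{J}\right|
\geq G\left(\frac{k+1}{2h}-\frac{k}{4h}\right)\geq\frac{G}{2h},
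\]
so $r|Dg|\geq G/16$.
\end{proof}

\subsection{The potential}\label{potential}

By Lemma \ref{fast} and (\ref{parseval}), some member of $\GG$ can be made larger within one step. Different members may prefer opposite directions, and in a fixed product of them the logarithmic derivatives may cancel. We therefore use a product whose exponents depend on the point.

Let
\[
\Lambda=\{(1+2^{-17})^j\ :\ j\in\mathbb{Z},\ |j|\leq m\}.
\]
By Lemma \ref{coeff}, we can choose $m=(s+d)^{O(1)}$ so that
\begin{equation}\label{thresholds}
\min\Lambda\leq2^{-3Md-8}\qquad\mbox{and}\qquad|g|<\max\Lambda\ \mbox{ on }Z^+\mbox{ for all }g\in\GG.
\end{equation}
Put $B=m(2m+1)(nd+2)$ and define
\begin{equation}\label{P}
P(\zz)=|w(\zz)|^B\prod_{g\in\GG}\ \prod_{\lambda\in\Lambda}\max\left\{1,\frac{|g(\zz)|}{\lambda}\right\}.
\end{equation}
On $Z^+$, each factor of the double product lies between $1$ and $(1+2^{-17})^{2m}\leq2^m$. Hence
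\begin{equation}\label{sandwich}
|w|^B\leq P\leq(2|w|)^B\qquad\mbox{on }Z^+.
\end{equation}
For $S\subseteq\GG\times\Lambda$, we call the polynomial
\[
f_S=w^B\prod_{(g,\lambda)\in S}\frac{g}{\lambda}
\]
a \emph{subproduct}. We have $|f_S|\leq P$ everywhere, for every $S$.

\begin{lemma}\label{ascent}
At every admissible point $\zz$ there is a subproduct $f$ such that
\[
\max_{|\sigma|\leq r}|f(\zz(\sigma))|\geq(1+2^{-17})P(\zz).
\]
\end{lemma}
\begin{proof}
Write $P$ for $P(\zz)$, and let $S=\{(g,\lambda):|g(\zz)|\geq\lambda\}$. Then $|f_S(\zz)|=P>0$. If $r|Df_S(\zz)|\geq P/128$, then (\ref{parseval}) gives
\[
\max_{|\sigma|\leq r}|f_S(\zz(\sigma))|^2\geq(1+2^{-14})P^2,
\]
and we take $f=f_S$.

Otherwise, take $g$ and $G$ from Lemma \ref{fast}. Let $\lambda$ be the least element of $\Lambda$ larger than $|g(\zz)|$, which exists by (\ref{thresholds}). Since $(g,\lambda)\notin S$, the polynomial $f=f_S\,g/\lambda$ is a subproduct. The product rule gives
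\[
|f(\zz)|=\frac{P\,|g(\zz)|}{\lambda},\qquad
r|Df(\zz)|\geq\frac{P}{\lambda}\left(\frac{G}{64}-\frac{|g(\zz)|}{128}\right)\geq\frac{PG}{128\lambda}.
\]
By (\ref{parseval}),
\[
\max_{|\sigma|\leq r}|f(\zz(\sigma))|^2\geq P^2\,\frac{|g(\zz)|^2+2^{-14}G^2}{\lambda^2}.
\]
If $\lambda=\min\Lambda$, then $\lambda\leq2^{-8}G$, and the last fraction is at least $4$. If not, then $\lambda\leq(1+2^{-17})|g(\zz)|$. As $G\geq|g(\zz)|$, the fraction is at least $(1+2^{-14})(1+2^{-17})^{-2}$. The lemma follows from $(1+2^{-17})^4\leq1+2^{-14}$.
\end{proof}

\subsection{The walk}

We now fix the remaining parameters. Put
\[
T^*=2^{19}B(2M+1).
\]
This is at most $(s+d)^{O(1)}$, whereas $M$ does not depend on $d$. So there is $d=s^{O(1)}$ with
\begin{equation}\label{order}
T^*\,2^{M-2d}\leq2^{-K},
\end{equation}
and we take the least such $d$.

By Lemma \ref{coeff}, there is an integer $\Delta=s^{O(1)}$ which bounds the degree in $\sigma$ of $f(\zz(\sigma))$ for all subproducts $f$. A subproduct has $s^{O(1)}$ factors, and these factors and their gradients are at most $2^{s^{O(1)}}$ on the convex set $Z^+$. We can therefore choose a precision $b=s^{O(1)}$ such that $2^{1-b}\leq2^{-M}/24$, and such that a displacement of norm at most $2^{1-b}$ inside $Z^+$ changes
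\begin{equation}\label{precision}
H\mbox{ by at most }2^{M-2d-1},\qquad\mbox{each subproduct by at most }2^{-BM-19}.
\end{equation}

One \emph{step} from an admissible rational point $\zz$ is performed as follows.
\begin{enumerate}
\item Compute $\vv_1(\zz),\ldots,\vv_d(\zz)$ and $r$.
\item Put $q=2^{20}\Delta$. For all integers $a_1,a_2$ with $a_1^2+a_2^2\leq q^2$, compute $\zz(\sigma)$ at $\sigma=r(a_1+a_2\sqrt{-1})/q$, and round its real and imaginary parts to the nearest multiples of $2^{-b}$.
\item Among these rounded points, move to one at which $P$ is largest.
\end{enumerate}
The \emph{walk} starts at $\zz_0$ and repeats this step until it reaches a point outside $Z$.

There is no Newton correction. Each step starts on the level curve of $H$ through the point just reached, and the small changes of level are allowed to accumulate. This matters, because a correction could destroy the gain in $P$.

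\begin{theorem}\label{mainwalk}
The walk ends after $s^{O(1)}$ bit operations. Its points $\zz_t=(\xx_t,\tau_t)$, $0\leq t\leq T$, have the following properties.
\begin{enumerate}
\item[(a)] We have $\zz_t\in Z$ for $t<T$, and $\zz_T\in Z^+\setminus Z$.
\item[(b)] We have $|J(\zz_t)|\,|\tau_t|^A\geq\frac12|J(\zz_0)|\,|\tau_0|^A$ for all $t$.
\item[(c)] For $t<T$, the point $\zz_t$ is joined to $\zz_{t+1}$ by a continuous path on which
\[
\|\xx\|\leq2,\qquad|\tau-\tau_t|\leq|\tau_t|/6,\qquad\|H-H(\zz_0)\|\leq2^{-K}.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that $\zz=\zz_t$ is admissible. By Lemma \ref{drift} and the choice of $b$, all points $\zz(\sigma)$ with $|\sigma|\leq r$ and their roundings lie in $Z^+$. Take $f$ from Lemma \ref{ascent}. Every point of the disc $|\sigma|\leq r$ is within $2^{-19}r/\Delta$ of a grid point of the disc. By (\ref{bernstein}), some grid point $\sigma$ therefore satisfies
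\[
|f(\zz(\sigma))|\geq(1-2^{-19})(1+2^{-17})P(\zz)\geq(1+2^{-18})P(\zz).
\]
We have $P(\zz)\geq2^{-BM}$ by (\ref{Mbounds}) and (\ref{sandwich}). So by (\ref{precision}), rounding decreases $|f|$ by at most $2^{-19}P(\zz)$. Since $P\geq|f|$, we obtain
\begin{equation}\label{gain}
P(\zz_{t+1})\geq(1+2^{-19})P(\zz_t).
\end{equation}

By induction, $P(\zz_{t+1})\geq P(\zz_0)$. Then (\ref{sandwich}) gives $2|w(\zz_{t+1})|\geq|w(\zz_0)|$. This proves (b), and shows that $\zz_{t+1}$ is admissible if it lies in $Z$.

Along the walk we have $2^{-BM}\leq P\leq2^{B(M+1)}$. By (\ref{gain}), $P$ at least doubles every $2^{19}$ steps. Hence the walk ends after $T\leq T^*$ steps, and (a) holds.

For (c), follow $\zz(\sigma)$ as $\sigma$ moves radially from $0$ to the chosen grid point, and then follow the segment to the rounded point. On this path $\tau$ changes by at most $|\tau_t|/8+|\tau_t|/24=|\tau_t|/6$. By Lemma \ref{drift} and (\ref{precision}), $H$ changes by at most $2^{M-2d}$. Summing over at most $T^*$ steps and using (\ref{order}) gives (c).

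It remains to bound the cost of a step. The points $\zz_t$ and all candidates have bit length $s^{O(1)}$. By Lemma \ref{coeff}, the vectors $\vv_k$ are computed in polynomial time, and $h\geq2^{-s^{O(1)}}$. There are $s^{O(1)}$ candidates. At a candidate with $J=0$ we have $P=0$. At any other candidate, $P^2$ is a product of $s^{O(1)}$ real rational numbers of bit length $s^{O(1)}$, all computable by Lemma \ref{coeff}. So the candidates can be compared exactly in polynomial time.
\end{proof}

\section{An Algorithm for Computing and Verifying Singular Solutions}\label{alg}

We apply Theorem \ref{mainwalk} to a Newton homotopy whose endpoint is at $\tau=\infty$. A small linear term makes the starting point regular. The exponent $A$ keeps the walk away from small values of $\tau$. In this section, $s$ bounds the size of $F$ and the bit length of $\tilde{\xx}$.

\begin{algorithm}\label{REF}REFINE

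\noindent\textbf{Input:} A square system $F$, a rational point $\tilde{\xx}$ and a positive integer $N$.

\vskip 0.1cm
\noindent\textbf{Output:} A rational point $\xx$.
\begin{enumerate}
\item If $F(\tilde{\xx})=\mathbf{0}$, return $\tilde{\xx}$. Otherwise translate the variables so that $\tilde{\xx}=\mathbf{0}$. Let $\beta$ be the largest modulus of a real or imaginary part of an entry of $F(\mathbf{0})$.
\item Among the numbers $j\beta/(32(n+1))$, $j=1,\ldots,n+1$, choose $c$ such that the matrix $\JF(\mathbf{0})+c\,\mathrm{Id}$ is nonsingular. Set
\[
H(\xx,\tau)=\tau F(\xx)-F(\mathbf{0})+c\,\xx,\qquad\zz_0=(\mathbf{0},1).
\]
\item Compute an upper bound $C=2^{s^{O(1)}}$ for $|J|$ on $\{\|\xx\|\leq1,\ |\tau|\leq1\}$. Let $A$ be the least positive integer with $(3/4)^AC<|J(\zz_0)|/2$. Let $K$ be the least integer with $K\geq N+1$ and $2^{-K}\leq\beta/16$.
\item Run the walk, and return $\xx_T$ in the original coordinates.
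\end{enumerate}
\end{algorithm}

\begin{theorem}\label{residual}
Algorithm \ref{REF} is deterministic and uses $(s+N)^{O(1)}$ bit operations on every input. Let $\Omega$ be the connected component of $\tilde{\xx}$ in
\[
\{\xx\in\CC^n\ :\ \|F(\xx)\|\leq2\|F(\tilde{\xx})\|\}.
\]
If $\Omega\subseteq\{\|\xx-\tilde{\xx}\|\leq1\}$, then the output $\xx$ lies in $\Omega$ and satisfies
\[
\|F(\xx)\|\leq2^{-N}\|F(\tilde{\xx})\|.
\]
\end{theorem}
\begin{proof}
We may assume $\tilde{\xx}=\mathbf{0}$ and $F(\mathbf{0})\neq\mathbf{0}$. The number $c$ exists because $\JF(\mathbf{0})$ has at most $n$ eigenvalues. The numbers $\beta$ and $J(\zz_0)$ are nonzero and rational, of bit length $s^{O(1)}$. Hence $A=s^{O(1)}$ and $K\leq N+s^{O(1)}$, and the cost bound follows from Theorem \ref{mainwalk}.

Let $t<T$. If $|\tau_t|\leq3/4$, then $|J(\zz_t)||\tau_t|^A\leq(3/4)^AC<|J(\zz_0)|/2$, contrary to (b). So $|\tau_t|>3/4$, and $|\tau|\geq5/8$ on all the paths in (c). On these paths we also have $\|\xx\|\leq2$ and $\|H\|\leq\beta/16$, since $H(\zz_0)=\mathbf{0}$. Using $c\leq\beta/32$ and $\beta\leq\|F(\mathbf{0})\|$, we get
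\begin{equation}\label{along}
|\tau|\,\|F(\xx)\|\leq\|F(\mathbf{0})\|+c\|\xx\|+\|H\|\leq\frac98\|F(\mathbf{0})\|.
\end{equation}
Thus $\|F(\xx)\|\leq\frac95\|F(\mathbf{0})\|$ along a continuous path from $\mathbf{0}$ to $\xx_T$, and so $\xx_T\in\Omega$. In particular $\|\xx_T\|\leq1$. By (a), we must have $|\tau_T|>2^K\geq2^{N+1}$. Now (\ref{along}) gives the asserted bound.
\end{proof}

The radius $1$ is only a normalization, and any other rational radius is handled by scaling. The hypothesis does not require an exact singular solution. It applies equally to the cluster of solutions that arises when the coefficients are rounded.

\begin{theorem}\label{forward}
Let $\hat{\xx}$ be an isolated solution of $F(\xx)=\mathbf{0}$ with isolation data $(R,\omega,\theta)$. Suppose that
\begin{equation}\label{basin}
\|\tilde{\xx}-\hat{\xx}\|\leq R\qquad\mbox{and}\qquad2\|F(\tilde{\xx})\|<\omega R^{\theta}.
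\end{equation}
Then Algorithm \ref{REF}, run with $\theta N$ in place of $N$, returns a point $\xx$ with $\|\xx-\hat{\xx}\|\leq2^{-N}$. It uses $(s+\theta N)^{O(1)}$ bit operations.
\end{theorem}
\begin{proof}
By (\ref{lojineq}) and (\ref{basin}), the connected set $\Omega$ does not meet the boundary of the box $\{\|\xx-\hat{\xx}\|\leq R\}$. It contains $\tilde{\xx}$, so it lies in this box, and hence within distance $2R\leq1$ of $\tilde{\xx}$. Theorem \ref{residual} and (\ref{lojineq}) give
\[
\omega\|\xx-\hat{\xx}\|^\theta\leq\|F(\xx)\|\leq2^{-\theta N}\omega R^\theta .
\]
Therefore $\|\xx-\hat{\xx}\|\leq2^{-N}R$.
\end{proof}

Condition (\ref{basin}) holds in a full neighborhood of every isolated solution. The algorithm does not use $R$ or $\omega$. It uses $\theta$ only to decide how small the residual must be, and any upper bound for $\theta$ will do.

We turn to verification in the sense of \cite{RG,LZ}. The regularity of a deflated system does not by itself certify that a solution is isolated. For instance, the origin is not an isolated solution of $\{x_1^2,x_1x_2\}$, yet one deflation makes it regular \cite{LLZ}. We certify isolatedness by a quadratic smoothing term which is small in modulus but dominant $2$-adically. Below, $\ee_k$ is the $k$-th unit vector.

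\begin{theorem}\label{verify}
Under the hypotheses of Theorem \ref{forward}, suppose that $\hat{\xx}$ is singular. In $(s+\theta N)^{O(1)}$ bit operations one can compute a rational point $\xx$, an integer $\kappa$, index sets $\{c_1,\ldots,c_\kappa\}$ and $\{k_1,\ldots,k_\kappa\}$, and a system
\[
\widetilde{F}(\yy)=F(\yy)-\bb_0-\sum_{i=1}^{\kappa}\Big(\sum_{j=1}^{\kappa}b_{ij}(y_{c_j}-x_{c_j})+\varepsilon(y_{c_i}-x_{c_i})^2\Big)\ee_{k_i}
\]
with the following properties.
\begin{enumerate}
\item[(i)] The smoothing parameters satisfy $\|\bb_0\|,|b_{ij}|,|\varepsilon|\leq2^{-N}$.
\item[(ii)] The point $\xx$ is an isolated solution of $\widetilde{F}$, of corank $\kappa$ and multiplicity $2^\kappa$.
\item[(iii)] We have $\|\xx-\hat{\xx}\|\leq2^{-N}$. Moreover, $\kappa$ is at least the corank of $\hat{\xx}$, with equality for all sufficiently large $N$.
\end{enumerate}
Property (ii) holds by construction and (i) is checked in exact arithmetic, so neither relies on (\ref{basin}) once the output is in hand.
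\end{theorem}
\begin{proof}
Let $C_1=2^{s^{O(1)}}$ be a Lipschitz constant for $F$ and for all minors of $\JF$ on the box of radius $1$ around $\tilde{\xx}$. Use Theorem \ref{forward} to compute a point $\xx$ of this box with $\|\xx-\hat{\xx}\|\leq2^{-nN}/C_1$. Put $\bb_0=F(\xx)$, so that $\|\bb_0\|\leq2^{-N}$.

Apply exact Gaussian elimination with complete pivoting to $\JF(\xx)$, and stop when no remaining entry has modulus larger than $2^{-N}$. Let $k_1,\ldots,k_\kappa$ and $c_1,\ldots,c_\kappa$ be the remaining rows and columns, and let $(b_{ij})$ be the remaining Schur complement.

If $n-\kappa>\rank(\JF(\hat{\xx}))$, then the minor on the pivot rows and columns vanishes at $\hat{\xx}$, but has modulus larger than $2^{-nN}$ at $\xx$. This contradicts the choice of $\xx$. So $\kappa$ is at least the corank of $\hat{\xx}$. Conversely, $\JF(\hat{\xx})$ is within $O(2^{-N})$ of a matrix of corank $\kappa$, which gives equality for large $N$. This proves (iii).

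We have $\widetilde{F}(\xx)=\mathbf{0}$, and the Jacobian matrix of $\widetilde{F}$ at $\xx$ has corank $\kappa$, since its Schur complement is zero. Put $u_i=y_{c_i}-x_{c_i}$. The pivot equations do not involve $\varepsilon$, and they express the other variables as analytic functions of $u$. After this substitution, the equation of index $k_i$ becomes
\[
Q_i(u)-\varepsilon u_i^2+O(\|u\|^3).
\]
The quadratic forms $Q_i$ have rational coefficients, do not depend on $\varepsilon$, and are computable in polynomial time from the first two derivatives of $F$ at $\xx$.

Take $\varepsilon=2^{-e}$, where $e\geq N$ exceeds the exponent of $2$ in a common integer denominator of these coefficients. Then (i) holds. Modulo the prime $1+\sqrt{-1}$, the forms $u_i^2-2^eQ_i(u)$ reduce to $u_i^2$. Their resultant is therefore congruent to $1$, and in particular it is nonzero. So the quadratic parts have no common zero other than $u=0$. It follows that $\xx$ is isolated and that its multiplicity is the product $2^\kappa$ of their degrees \cite[\S12.4]{Fulton}.
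\end{proof}

The multiplicity in (ii) is that of the perturbed system, and it may be smaller than $\mu$. Example \ref{subset} shows that $\mu$ itself cannot be expected within this time bound.

\paragraph{Special case}
For homogeneous systems no starting point is needed. The result below is a worst-case statement about residuals. It should be compared with the average-case solutions of Smale's 17th problem in \cite{BP,Lairez}, which concern approximate zeros in the sense of Newton's method.

\begin{theorem}\label{homog}
Let $F$ be a system of size at most $s$, consisting of $n$ homogeneous polynomials of positive degrees in $n+1$ variables. A rational point $\zz\neq\mathbf{0}$ with $\|F(\zz/\|\zz\|)\|\leq2^{-N}$ can be computed deterministically in $(s+N)^{O(1)}$ bit operations.
\end{theorem}
\begin{proof}
Write $\zz=(\xx,\tau)$. Choose $\zz_0=(\mathbf{0},2^{-e})$ with $0\leq e\leq N+s^{O(1)}$ so that $\|F(\zz_0)\|\leq2^{-N-2}$. Choose $c$ among the numbers $j2^{-N-3}/(n+1)$, $j=1,\ldots,n+1$, so that $\JF(\zz_0)+c\,\mathrm{Id}$ is nonsingular. Apply Theorem \ref{mainwalk} to $H=F+c\,\xx$ with $A=1$ and $K=N+2$. The endpoint satisfies $\|\zz_T\|>1$ and
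\[
\|F(\zz_T)\|\leq\|F(\zz_0)\|+2^{-K}+2c\leq2^{-N}.
\]
By homogeneity, dividing $\zz_T$ by its norm does not increase the residual.
\end{proof}

\section{Examples}\label{exa}

The first example gives an explicit set of starting points for a standard benchmark.

\begin{example}\cite[DZ1]{DZ}
Consider the system
\[
F=\{x_1^4-x_2x_3x_4,\ x_2^4-x_1x_3x_4,\ x_3^4-x_1x_2x_4,\ x_4^4-x_1x_2x_3\},
\]
whose solution at the origin has corank $4$ and multiplicity $131$.
\end{example}
Let $0<t=\|\xx\|\leq1/2$, and suppose that $\|F(\xx)\|<t^4/4$. The identities $x_if_i-x_jf_j=x_i^5-x_j^5$ give $|x_j|^5\geq t^5/2$ for all $j$. Then $|f_1|\geq2^{-3/5}t^3-t^4>t^4/4$, a contradiction. So $(R,\omega,\theta)=(1/2,1/4,4)$ are isolation data. Since $\|F(\xx)\|\leq t^3+t^4$, condition (\ref{basin}) holds for every $\tilde{\xx}$ with $\|\tilde{\xx}\|\leq0.18$.

The second example separates the cost of computing a solution from the cost of computing its multiplicity.

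\begin{example}\label{subset}
Given integers $a_0,\ldots,a_n$, consider the following system in $x_0,\ldots,x_n$:
\[
f_0=x_0^2-a_0x_0+\sum_{i=1}^na_ix_i,\qquad f_i=x_i(x_i-x_0)\quad(1\leq i\leq n).
\]
\end{example}
The equations $f_1,\ldots,f_n$ define a reduced complete intersection. It is the union of the $2^n$ lines $x_i=\epsilon_ix_0$, where $\epsilon\in\{0,1\}^n$. On such a line, $f_0$ has order $2$ if $\sum a_i\epsilon_i=a_0$, and order $1$ otherwise. Hence the origin has multiplicity
\[
\mu=2^n+\#\Big\{\epsilon\in\{0,1\}^n\ :\ \sum_{i=1}^n a_i\epsilon_i=a_0\Big\}.
\]
Computing $\mu$ amounts to counting the solutions of a subset sum problem, which is $\#\mathrm{P}$-hard.

On the other hand, put $\alpha=|a_1|+\cdots+|a_n|$ and let $0<t=\|\xx\|\leq1/2$. If $|x_0|<t/2$, then $|f_i|\geq t^2/2$ for some $i\geq1$. Otherwise each $x_i$ is within $4\|F\|/t$ of $0$ or of $x_0$. For some integer $k$ we then have
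\[
\|F\|\geq|f_0|\geq|x_0|\,|k+x_0|-\frac{4\alpha\|F\|}{t}\geq\frac{t^2}{4}-\frac{4\alpha\|F\|}{t}.
\]
In both cases $\|F(\xx)\|\geq t^3/(16\alpha+2)$. So the whole family has isolation data with $R=1/2$ and $\theta=3$, and (\ref{basin}) asks for only polynomially many correct bits. Theorems \ref{forward} and \ref{verify} thus give polynomial time on a family whose multiplicities are exponentially large and $\#\mathrm{P}$-hard to compute.

\end{document}
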